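\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,amscd,enumerate}
\usepackage[margin=3.1cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{Flattening with complete intersection fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a dominant separated morphism of finite type between integral Noetherian schemes becomes flat, with local complete intersection fibers, after projective birational modifications of its source and of its base. Neither function field is extended, and nothing is assumed on the dimension or on the characteristic. The main step is the construction of equivariant compactifications of a split torus which are syntomic over a compactification of a given quotient torus.
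\end{abstract}

\section*{Introduction}

Let $f:X\to S$ be a dominant separated morphism of finite type between integral Noetherian schemes. A \textbf{modification} is a projective birational morphism of integral schemes. Raynaud and Gruson proved in \cite{RG} that $f$ becomes flat after modifications of $X$ and $S$, but their theorem says nothing about the singularities of the fibers. Good fibers are usually obtained by allowing an \textbf{alteration} of $S$, that is, by extending its function field. This is the case in the work of de Jong \cite{dJ} and, in characteristic zero, in the semistable reduction theorems of Abramovich and Karu \cite{AK} and of Adiprasito, Liu and Temkin \cite{ALT}.

\medskip

Much less is known when both function fields are kept fixed. The double cover $z\mapsto z^2$ shows that the fibers cannot be made reduced. For generically finite $f$ one may ask for a finite morphism between nonsingular models. This is the problem of \textbf{simultaneous resolution}, and Abhyankar showed in \cite{Abh} that it has no solution in general. Cutkosky \cite{Cut} disproved Abhyankar's weaker conjecture, in which only the source has to be nonsingular. In characteristic zero, the methods of \cite{AK} give without alteration a flat toroidal morphism. Its fibers are Cohen--Macaulay, but need not be Gorenstein.

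\medskip

A flat morphism between regular schemes is \textbf{syntomic}: its fibers are local complete intersections. We show that this part of simultaneous resolution survives in full generality. Every $f$ becomes syntomic after modifications of $X$ and $S$, see Theorem \ref{main}. To our knowledge this is new even for generically finite morphisms of complex varieties. The closest earlier results are of three kinds. Gabber, Liu and Lorenzini treat finite morphisms to a Dedekind scheme in \cite[Proposition 3.2]{GLL}. Kawasaki \cite{Kaw} and \v{C}esnavi\v{c}ius \cite{Ces} construct Cohen--Macaulay modifications of a single scheme. Finally, Popescu shows in \cite{Po1}, \cite{Po2}, \cite{Po3} that various extensions of valuation rings are limits of complete intersection algebras, and he raises in \cite{Po1} the possibility of a complete intersection version of desingularization. His results concern one valuation at a time, whereas a modification has to serve all valuations at once.

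\medskip

In Section \ref{first} we reduce the theorem to the case of a projection of split tori. We embed the generic point of $X$ in a torus by means of a family of polynomials which is stable under Euclidean division. This step uses known ideas: the key polynomials of MacLane \cite{Mac}, described by distances to roots as in \cite{Nov}, the toric embeddings of Teissier \cite{Tei}, and the multiplication map of Tevelev \cite{Tev}.

\medskip

In Section \ref{toric} we treat tori. Toric resolution would suffice over a base of dimension at most one, but in general it destroys flatness. We work instead with non-normal toric varieties. Their charts are built by repeatedly extracting roots of prime order of monomials, which are chosen by Diophantine approximation. The induction is on an index attached to the non-vertical walls of a fan, and is reminiscent of the $\pi$-desingularization of Morelli \cite{Mor}.

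\section{Syntomic models}\label{first}

A morphism is called projective if its source is a closed subscheme of a projective space over its target. We use the following standard facts, see \cite{St}.
\begin{enumerate}[(S1)]
\item Syntomic morphisms are stable under composition and base change, and the property is local on the source for the smooth topology.
\item Let $Z$ be defined by $c$ equations in a smooth $U$-scheme of relative dimension $r$. If the fiber of $Z\to U$ has dimension at most $r-c$ at a point, then $Z\to U$ is syntomic near that point.
\item A scheme which is flat over an integral scheme, with integral generic fiber, is integral.
\end{enumerate}

\begin{thm}\label{main}
Let $f:X\to S$ be a dominant separated morphism of finite type between integral Noetherian schemes. There exists a commutative diagram
$$\begin{CD} X' @>>> X\\ @V{f'}VV @VV{f}V\\ S' @>>> S\end{CD}$$
in which the horizontal arrows are modifications and $f'$ is syntomic.
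\end{thm}

We do not claim that $X'$ is normal, nor that $X'\to X$ is an isomorphism over a prescribed open subset.

\begin{defi}
Let $M$ be a lattice. A \textbf{toric model} of $M$ is an integral projective $\Z$-scheme $Y$ containing $\Spec\Z[M]$ as an open subscheme, together with a covering by open charts $\Spec\Z[P]$, where the $P$ are finitely generated submonoids generating the group $M$. It \textbf{resolves} a subset $E$ of $M$ if each $P$ contains $e$ or $-e$ for every $e\in E$.

If $B$ is a toric model of a sublattice $M_0$, a morphism $Y\to B$ is \textbf{toric} if it sends each chart $\Spec\Z[P]$ to a chart $\Spec\Z[Q]$ through an inclusion $Q\subset P$ inside $M$.
\end{defi}

\begin{thm}\label{tori}
Let $M=M_0\oplus\Z^r$ be a lattice and $E$ a finite subset of $M$. There exist a toric model $Y$ of $M$ resolving $E$, a toric model $B$ of $M_0$ and a syntomic toric morphism $Y\to B$.
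\end{thm}

Theorem \ref{tori} is proved in Section \ref{toric}. In Section \ref{euclid} we study expansions of polynomials in one variable, in Section \ref{reduction} we deduce Theorem \ref{main} from Theorem \ref{tori}, and in Section \ref{cons} we give some consequences.

\subsection{Euclidean expansions}\label{euclid}

Let $L=K(t)$ be a nontrivial simple extension of a field $K$. If $t$ is algebraic, we denote by $\Theta\in K[\xi]$ its minimal polynomial. A polynomial in $K[\xi]$ is called admissible if it is monic, nonconstant and, in the algebraic case, of degree less than $\deg\Theta$. For a set $\Phi$ of admissible polynomials we put $\Phi^+=\Phi\cup\{\Theta\}$ in the algebraic case and $\Phi^+=\Phi$ otherwise.

\begin{defi}
A finite set $\Phi$ of admissible polynomials is \textbf{closed} if it contains $\xi$ and if, for all $\varphi\in\Phi$ and $\psi\in\Phi^+$ with $\deg\varphi\leqslant\deg\psi$, the $\varphi$-adic expansion of $\psi$ has the form
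\begin{equation}\label{exp}
\psi=\sum_i c_i\,a_i\,\varphi^i,\qquad c_i\in K^\times,\quad a_i\in\Phi\cup\{1\},\quad \deg a_i<\deg\varphi,
\end{equation}
the terms equal to zero being omitted.
\end{defi}

Every finite set of admissible polynomials is contained in a closed one. Indeed, we may adjoin the missing $a_i$ by decreasing induction on $\deg\varphi$, since they have smaller degree than $\varphi$.

\medskip

We fix a closed set $\Phi$ and a total order on $\Phi^+$ which refines the degree and begins with $\xi$. Let $v$ be a valuation of $L$, extended to an algebraic closure $\overline L$. For a nonconstant polynomial $h$ we denote by $\delta(h)$ the maximum of $v(t-\beta)$ over the roots $\beta$ of $h$. Thus $\delta$ is finite on $\Phi$, and $\delta(\Theta)=\infty$. We say that $\psi\in\Phi^+$ is a \textbf{record} if $\delta(\psi)>\delta(\varphi)$ for all $\varphi<\psi$. For $\psi\neq\xi$ we denote by $p(\psi)$ the last record strictly before $\psi$.

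\begin{prop}\label{record}
Let $\psi\in\Phi^+\setminus\{\xi\}$ and $\varphi=p(\psi)$. Let $\mu$ be the smallest of the values $v(c_ia_i(t)\varphi(t)^i)$ in \eqref{exp}. Then $v(\psi(t))>\mu$ if $\psi$ is a record, and $v(\psi(t))=\mu$ otherwise.
\end{prop}

\begin{proof}
Put $\rho=\delta(\varphi)$. For a nonzero $h=\sum b_j(\xi-t)^j$ in $\overline L[\xi]$, let $\nu(h)=\min_j(v(b_j)+j\rho)$, and let $j(h)$ be the largest index at which the minimum is attained. Both $\nu$ and $j$ are additive on products. By factoring $h$ we see that $j(h)$ is the number of roots $\beta$ with $v(t-\beta)\geqslant\rho$. We also see that $\nu(h)\leqslant v(h(t))$, with equality if and only if no root satisfies $v(t-\beta)>\rho$.

The nonconstant $a_i$ precede the record $\varphi$. Hence $j(a_i)=0$, while $j(\varphi)>0$. The integers $j(c_ia_i\varphi^i)$ are therefore distinct, so that no cancellation occurs in \eqref{exp}:
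$$\nu(\psi)=\min_i\nu(c_ia_i\varphi^i)=\mu.$$
Finally, $\psi$ is a record if and only if $\delta(\psi)>\rho$.
\end{proof}

\subsection{Reduction to the case of tori}\label{reduction}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{tori}]
By Chow's lemma we may suppose that $X$ is open in an integral projective $S$-scheme, and it suffices to treat the latter. So let $X$ be closed in $\mathbb P^q_S$. Let $K\subset L$ be the function fields of $S$ and $X$. If $L=K$ we take $X'=S'=X$.

We first reduce to a simple extension. Let $L=K_1(t)$, where $K_1$ needs fewer generators over $K$ than $L$ does. We choose a projective model $X_1$ of $K_1$ over $S$ and, passing to the closure of a graph, we suppose that $X$ maps to $X_1$. The simple case gives a syntomic morphism $X'\to X_1'$. By induction there is a modification $X_1''$ of $X_1'$ which is syntomic over a modification $S'$ of $S$. By (S1) and (S3), the scheme $X'\times_{X_1'}X_1''$ answers the question.

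\medskip

From now on $L=K(t)\neq K$. We choose a closed set $\Phi$ such that the nonzero homogeneous coordinates of the generic point of $X$ lie in the group generated by $K^\times$ and the $\varphi(t)$, $\varphi\in\Phi$. Let $C\subset K^\times$ be a finite set containing the constants used here and all the $c_i$ in \eqref{exp}. We put $M_0=\Z^C$ and $M=M_0\oplus\Z^\Phi$, and we denote by $y_c$ and $y_\varphi$ the corresponding variables of $\Z[M]$. Let $u:M\to L^\times$ be given by $y_c\mapsto c$ and $y_\varphi\mapsto\varphi(t)$. For $\varphi<\psi$, the expansion \eqref{exp} gives a relation
$$R_{\psi,\varphi}=y_\psi-\sum_i y_{c_i}\,y_{a_i}\,y_\varphi^i\ \in\Z[M],$$
where $y_{a_i}$ is to be read as $1$ if $a_i=1$, and $y_\Theta$ as $0$. We write the nonzero homogeneous coordinates as $u(m_j)$. Let $E$ consist of the differences $m_j-m_{j'}$ and of the differences of two exponents occurring in the same relation. Let $Y\to B$ be given by Theorem \ref{tori}.

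The homomorphism $u$ defines a $K$-point of $B$ and an $L$-point of $Y$. We denote by $S'$ the schematic closure of $\Spec K$ in $S\times B$, which is a modification of $S$, and we put $Y'=Y\times_BS'$. This scheme is syntomic over $S'$. Its generic fiber is a toric variety with torus $T_K$, where $T=\mathbb G_m^\Phi$, so that $Y'$ is integral. Let $X'$ be the schematic closure of $\Spec L$ in $Y'$. On a chart $\Spec\Z[P]$, the preorder $m-m'\in P$ is total on the $m_j$. Hence the $\chi^{m_j}$ define a morphism $X'\to X$, and it is a modification.

\medskip

Let $x\in X'$. We show that $X'\to S'$ is syntomic at $x$. We choose a chart such that $U=\Spec\Z[P]\times_BS'$ contains $x$, and a valuation $v$ of $L$ whose ring dominates $\mathcal O_{X',x}$. For $\psi\in\Phi^+\setminus\{\xi\}$, we divide $R_{\psi,p(\psi)}$ by one of its monomials which is smallest for the preorder defined by $P$. We obtain $g_\psi\in\Z[P]$. The terms of $g_\psi$ which do not vanish at $x$ come exactly from the terms of $R_{\psi,p(\psi)}$ of smallest value. Let $Z\subset U$ be the zero scheme of the $g_\psi$. It contains $X'\cap U$. There are $|\Phi|-e$ equations, where $e\in\{0,1\}$ is the transcendence degree of $L/K$.

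The torus $T$ acts on $U$ over $S'$. Let $\mathcal Z\subset T\times U$ be the inverse image of $Z$ under the action. By Proposition \ref{record}, the fiber of the projection $\mathcal Z\to U$ over $x$ is defined in $T_{k(x)}$ by equations of two kinds. If $\psi$ is not a record, its equation expresses $y_\psi$ in terms of the preceding coordinates. If $\psi$ is a record and $\varphi=p(\psi)$, its equation reads
$$\sum_{i\in I}b_i\,y_{a_i}\,y_\varphi^i=0,\qquad I\neq\emptyset,\quad b_i\in k(x)^\times,$$
and it makes $y_\varphi$ algebraic over the coordinates preceding it. So, at every point of the fiber, each coordinate is algebraic over the preceding ones, except possibly the one indexed by the last record of $\Phi^+$. If $e=0$ the last record is $\Theta$, which indexes no coordinate. The fiber thus has dimension at most $e$, and by (S2) the projection $\mathcal Z\to U$ is syntomic near $(1,x)$. The map $(h,y)\mapsto(h,h\cdot y)$ identifies $\mathcal Z$ with $T\times Z$ over $S'$. By (S1), the morphism $Z\to S'$ is syntomic near $x$.

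It remains to see that $Z=X'$ near $x$. As $\mathcal Z$ is flat over $U$ near $(1,x)$, its associated points there lie over the generic point of $U$. Therefore the associated points of $\mathcal O_{Z,x}$ lie in $T_K$. The relations eliminate the variables $y_\psi$, $\psi\neq\xi$, one after the other, so that $Z\cap T_K$ is $\Spec K[\xi,\Phi^{-1}]$ if $e=1$ and $\Spec L$ if $e=0$. Hence $\mathcal O_{Z,x}$ embeds in $L$, and it equals $\mathcal O_{X',x}$.
\end{proof}

\subsection{Some consequences}\label{cons}

By (S1) and (S3), the scheme $S'$ in Theorem \ref{main} may be replaced by any of its modifications.

\begin{cor}
Let $f$ be as in Theorem \ref{main}.
\begin{enumerate}[(1)]
\item If $f$ is proper and generically finite, then $f'$ is finite and locally free, with complete intersection fibers.
\item If the generic fiber of $f$ is a regular curve, then $f'$ has the same generic fiber.
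\item If $S$ is separated and of finite type over a field or over $\Z$, we may require in addition that the local rings of $X'$ and $S'$ are complete intersections. Over a field of characteristic zero we may take $S'$ smooth.
\end{enumerate}
\end{cor}

\begin{proof}
In (1) the morphism $f'$ is proper and flat of relative dimension zero. For (2), a regular curve has no nontrivial modification. For (3), we apply Theorem \ref{main} to the dominant morphism from $S'$ to the spectrum of a field or of $\Z$, or we apply Hironaka's theorem, and we pull back $f'$.
\end{proof}

\begin{cor}
Let $\mathcal O$ be an arbitrary valuation ring. Every integral flat projective $\mathcal O$-scheme $X$ has a modification which is syntomic over $\mathcal O$.
\end{cor}

\begin{proof}
Let $K$ be the fraction field of $\mathcal O$. The generic fiber $X_K\subset\mathbb P^q_K$ descends to the fraction field $K_0$ of a finitely generated subring $A$ of $\mathcal O$. Let $X_0$ be the closure in $\mathbb P^q_A$ of the descended variety, and let $X_0'\to S'$ be given by Theorem \ref{main} for $X_0\to\Spec A$. By the valuative criterion, $\Spec\mathcal O\to\Spec A$ lifts to $S'$. The scheme $X_0'\times_{S'}\Spec\mathcal O$ is syntomic and projective over $\mathcal O$. It is integral by (S3), because $K_0(X_0)\otimes_{K_0}K$ is a domain. It therefore maps birationally onto $X$.
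\end{proof}

\section{Syntomic compactifications of tori}\label{toric}

We now prove Theorem \ref{tori}. Until the last proof of the section we suppose that $r=1$. In Section \ref{layer} we introduce the combinatorial data describing our compactifications, and an integer, the degree, whose value $1$ gives the desired morphism. Sections \ref{approx} and \ref{roofs} provide the functions that we use in Section \ref{lower} to lower the degree. We refer to \cite{CLS} for normal toric varieties.

\medskip

We write $M=M_0\oplus\Z s$ and $N=\operatorname{Hom}(M,\R)=N_0\times\R$. We denote by $\pi:N\to N_0$ the projection, and we think of its fibers as vertical. All cones are rational and polyhedral. A function is called piecewise linear if it is continuous and given by rational linear forms on finitely many cones covering its domain. Its \textbf{pieces} on an open set are the linear forms with which it agrees on some nonempty open subset of that set.

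\begin{lem}\label{PL}
Let $a$ and $b$ be piecewise linear functions on a finite union of cones. Suppose that $b\geqslant0$ and that $a\leqslant0$ wherever $b=0$. Then $a\leqslant Hb$ for all large integers $H$.
\end{lem}

\begin{proof}
It suffices to check this on the rays of a fan on whose cones $a$ and $b$ are linear.
\end{proof}

\subsection{Layerings and atlases}\label{layer}

\begin{defi}
A \textbf{layering} is a pair $(W,k)$, where $W\subset N$ is the union of the graphs of piecewise linear functions $v_1\leqslant\cdots\leqslant v_q$ on $N_0$, with $q\geqslant1$, and $k$ is a locally constant function from $N\setminus W$ to the positive integers. The connected components of $N\setminus W$ are the \textbf{regions}. The lattice of a region $R$ is $M_R=M_0\oplus\Z\,k(R)s$. The \textbf{slope} of an element of $M_R$ is its coefficient on $k(R)s$.
\end{defi}

Put $v_0=-\infty$ and $v_{q+1}=+\infty$. A region $R$ is the set $\{v_i<s<v_{i+1}\}$ over a connected component $O$ of $\{v_i<v_{i+1}\}$. We can \textbf{cut} $R$ by the graph of a rational linear form $h$, that is, add to $W$ the part of this graph lying in $R$. The result is again a union of graphs: we adjoin the function equal to the median of $v_i,h,v_{i+1}$ on $O$ and to $v_i$ elsewhere, and we sort the functions again.

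Let $\Sigma_0$ be a complete fan in $N_0$ on whose cones the $v_i$ are linear. The graphs divide the sets $\pi^{-1}(\beta)$, $\beta\in\Sigma_0$, into the cones of a complete fan $\Sigma$ in $N$. We say that $\Sigma$ is \textbf{adapted} to $W$. The interior of a maximal cone $\sigma$ of $\Sigma$ lies in a region $R$, and we put
$$M_\sigma=M_R,\qquad Q_\sigma=\sigma^\vee\cap M_\sigma.$$
A cone of codimension one is called a facet, and a facet contained in $W$ is called a \textbf{wall}.

\begin{defi}
An \textbf{atlas} consists of a layering $(W,k)$, an adapted fan $\Sigma$ and, for each maximal cone $\sigma$, a finitely generated monoid $P_\sigma$ which generates the group $M$, with $Q_\sigma\subset P_\sigma\subset\sigma^\vee\cap M$. We require:
\begin{enumerate}
\item[(A1)] The ring $\Z[P_\sigma]$ is syntomic over $\Z[Q_\sigma]$.
\item[(A2)] For each $\tau\in\Sigma$, the monoid $P_\tau=P_\sigma+\Z(P_\sigma\cap\tau^\perp)$ and the group $M_\sigma+P_\tau^\times$ do not depend on the maximal cone $\sigma\supset\tau$.
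\end{enumerate}
An atlas \textbf{dominates} another one if its fan is finer and $P'_{\sigma'}\supset P_\sigma$ for maximal cones $\sigma'\subset\sigma$.
\end{defi}

It suffices to check (A2) on facets, because two maximal cones containing $\tau$ are linked by a sequence of maximal cones meeting along facets which contain $\tau$.

Since $P_\tau^\times\subset\tau^\perp$, the lattice $M_\sigma|_\tau$ of restrictions to $\tau$ does not depend on $\sigma\supset\tau$. The \textbf{degree} of a wall $\tau$ is the index of $M_0|_\tau$ in $M_\sigma|_\tau$. It is also the absolute value of the slope of a generator of $M_\sigma\cap\tau^\perp$. The degree of the atlas is the largest degree of a wall. For $x\in W$ we put
$$n_x=[M_\sigma(x):M_0(x)],$$
where $\sigma$ is any maximal cone containing $x$ and $M_\sigma(x)\subset\R$ is the group of values at $x$. At a very general point of a wall, $n_x$ is the degree of the wall. If an element of $M_\sigma$ vanishes at $x$, then $n_x$ divides its slope.

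\begin{prop}\label{one}
Consider an atlas of degree $1$ whose fan $\Sigma_0$ is smooth and projective, and let $B$ be the toric scheme of $\Sigma_0$. The schemes $\Spec\Z[P_\sigma]$ glue to a toric model $Y$ of $M$, and the toric morphism $Y\to B$ is syntomic.
\end{prop}

\begin{proof}
They glue by (A2). The normal toric scheme of $\Sigma$ is finite and surjective over $Y$, so that $Y$ is separated and proper. As $P_\tau^\times$ has finite index in $M\cap\tau^\perp$, a multiple of the function $\sum_i|s-v_i|$ defines a line bundle on $Y$. This function is strictly convex over each cone of $\Sigma_0$. The line bundle is therefore ample relative to $B$ on the normalization, hence on $Y$. Thus $Y$ is projective.

Let $\sigma$ be a maximal cone over $\beta$, and $A=\Z[\beta^\vee\cap M_0]$. If $\sigma$ lies between two walls, it is defined over $\beta$ by $a\geqslant0$ and $b\geqslant0$, where $a,b\in M_\sigma$ have slopes $1$ and $-1$. Then
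$$\Z[Q_\sigma]=A[y,y']/(yy'-\chi^{a+b}).$$
Otherwise $\Z[Q_\sigma]=A[y]$. In both cases $\Z[Q_\sigma]$ is syntomic over $A$, and we conclude by (A1).
\end{proof}

The next proposition is our only way of producing new atlases. Primes refer to the new layering.

\begin{prop}\label{transfer}
Let $(W,k,\Sigma,P)$ be an atlas and $\ell$ a prime number. Let $(W',k')$ be a layering with $W'\supset W$, and $\Sigma'$ an adapted fan refining $\Sigma$. Let $z\geqslant0$ be a function on $N$ given by a linear form $z_{\sigma'}$ on each maximal cone $\sigma'$ of $\Sigma'$. We suppose that:
\begin{enumerate}[(1)]
\item For maximal cones $\sigma'\subset\sigma$, either $z_{\sigma'}=0$ and $k'=k$ inside $\sigma'$, or else $k'=\ell k$ inside $\sigma'$, the form $z_{\sigma'}$ lies in $M_\sigma\setminus M'_{\sigma'}$ and $Q_\sigma\subset Q'_{\sigma'}+\N z_{\sigma'}$.
\item Let $\tau'=\sigma'_1\cap\sigma'_2$ be a facet on which $z$ is not identically zero. If $\tau'\subset W$, the wall of $\Sigma$ containing $\tau'$ has degree divisible by $\ell$. If $\tau'\not\subset W$, then $z_{\sigma_1'}-z_{\sigma_2'}\in M'_{\sigma_1'}$.
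\end{enumerate}
Then the monoids $P'_{\sigma'}=P_\sigma+Q'_{\sigma'}+\N z_{\sigma'}$ form an atlas which dominates the given one. In particular, taking $z=0$, we may refine $\Sigma_0$ at will.
\end{prop}

\begin{proof}
Put $J=Q'_{\sigma'}+\N z_{\sigma'}$. This monoid contains $Q_\sigma$ and generates $M_\sigma$. The ring $\Z[J]$ is either $\Z[Q'_{\sigma'}]$ or $\Z[Q'_{\sigma'}][y]/(y^\ell-\chi^{\ell z_{\sigma'}})$. The ring $\Z[P_\sigma]\otimes_{\Z[Q_\sigma]}\Z[J]$ is syntomic over $\Z[J]$. Being flat, it embeds in its localization $\Z[P_\sigma+M_\sigma]$, so it is equal to $\Z[P'_{\sigma'}]$. This proves (A1).

Let $\tau'=\sigma_1'\cap\sigma_2'$ be a facet, with $\sigma_i'\subset\sigma_i$. We write $M_i$, $M_i'$, $z_i$ for $M_{\sigma_i}$, $M'_{\sigma_i'}$, $z_{\sigma_i'}$. Let $\tau$ be the smallest cone of $\Sigma$ containing $\tau'$, and $U=P_\tau^\times$. By (A2), the group $G=M_i+U$ does not depend on $i$. The localization of $P'_{\sigma_i'}$ at $\tau'$ is
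$$P_\tau+\big(\tau'^\vee\cap(M_i'+U)\big)+\N z_i.$$
If $z$ vanishes on $\tau'$, then $z_i$ is a unit of this monoid and $M_i'+\Z z_i=M_i$. The monoid is then $P_\tau+(\tau'^\vee\cap G)$, and (A2) follows.

Otherwise it suffices to show that $M_1'+U=M_2'+U$ and that this group contains $z_1-z_2$. This is clear if $\tau'\not\subset W$, for then $M_1'=M_2'$. If $\tau'\subset W$, then $\tau$ is a wall and $U$ contains $M_i\cap\tau^\perp$, so that $G\cap\tau^\perp=U$. In particular $z_1-z_2\in U$. Moreover $G/(M_0+U)$ is cyclic, of order the degree of $\tau$, and both $M_1'$ and $M_2'$ map onto its unique subgroup of index $\ell$.
\end{proof}

\subsection{An approximation statement}\label{approx}

Let $\Lambda_0\subset\Lambda$ be lattices with cyclic quotient of order $n$, and $V=\operatorname{Hom}(\Lambda,\R)$. Let $\ell$ be a prime factor of $n$, and $d$ a positive multiple of $n$. The sublattice $\Lambda'=\Lambda_0+\ell\Lambda$ has index $\ell$. By the class of an element we mean its class in $\Lambda/\Lambda'$. If $g$ is a nonzero class and $\varphi\notin\Lambda'$, we denote by $[\varphi:g]$ the integer $a\in\{1,\ldots,\ell-1\}$ such that $\varphi$ has class $ag$.

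We fix two surjections $\gamma^+,\gamma^-:\Lambda\to\Z/n$ with kernel $\Lambda_0$. For $\zeta\notin\Lambda'$, we denote by $c^\pm(\zeta)$ the unique integer such that
$$d-n<c^\pm(\zeta)<d,\qquad c^\pm(\zeta)\equiv\gamma^\pm(\zeta)\pmod n.$$
The chambers of a finite subset of $\Lambda\setminus\Lambda'$ are the connected components of the open subset of $V$ where none of its elements vanishes.

\begin{prop}\label{dioph}
Let $F\subset\Lambda\setminus\Lambda'$ be finite and nonempty, $\mu=\min_{\varphi\in F}|\varphi|$, and $h$ a positive integer. For each sign, let $\Psi^\pm$ be a finite set of pairs $(\psi,m)$ with $\psi\in\Lambda$, $1\leqslant m\leqslant d$ and $m\equiv\gamma^\pm(\psi)\pmod n$.

There exist a finite set $G=-G$, with $F\subset G\subset\Lambda\setminus\Lambda'$, and a nonzero class $g_C$ for each chamber $C$ of $G$, with the following property. For each $x\in C$ and each sign, some $\zeta\in G$ of class $g_C$ satisfies $\zeta(x)>0$ and
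\begin{enumerate}[(a)]
\item $[\varphi:g_C]\,\zeta(x)\leqslant\varphi(x)$ for all $\varphi\in F$ with $\varphi(x)>0$;
\item $m\,\zeta(x)\leqslant c^\pm(\zeta)\,\psi(x)$ for all $(\psi,m)\in\Psi^\pm$ with $h\psi(x)>\mu(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
These conditions make sense with a total order on the group $\Lambda$ in place of the point $x$. The total orders form a compact subset of $\{\pm\}^{\Lambda\setminus\{0\}}$, see \cite{Sik}. We call two orders equivalent if they give the same signs to the elements of $\Lambda\setminus\Lambda'$. We first find $\zeta$ for one order and one sign, in a class $g$ which depends only on the equivalence class of the order.

\medskip

Let $I$ be the set of $a\in\Lambda$ such that $j|a|<|\zeta|$ for all $j\geqslant1$ and all $\zeta\notin\Lambda'$. It is a convex subgroup contained in $\Lambda'$. An element $a$ of $\Lambda'$ lies outside $I$ if and only if $\zeta+ja<0$ for some positive $\zeta\notin\Lambda'$ and some $j\in\Z$, and then $a$ and $j$ have opposite signs. Thus $I$ and the ordered group $\Lambda/I$ depend only on the equivalence class. The $\varphi$ and $\psi$ concerned by (a) and (b) are positive in $\Lambda/I$.

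Let $\Delta$ be the smallest nonzero convex subgroup of $\Lambda/I$. It embeds in $\R$ as an ordered group and, by the definition of $I$, it is not contained in $\Lambda'/I$. If $\Delta$ is dense in $\R$, so is each coset of $\Delta\cap(\Lambda'/I)$. We then take any nonzero class $g$, and $\zeta$ of class $g$, positive in $\Delta$ and so small that $d\zeta$ is less than all the $\varphi$ and $\psi$ concerned.

Otherwise $\Delta=\Z\varepsilon$ with $\varepsilon>0$, and we let $g$ be the class of $\varepsilon$. We have $\gamma^\pm(I)=n'\Z/n\Z$ with $\ell\mid n'\mid n$. So we can choose a lift $\zeta$ of $\varepsilon$ such that $c=c^\pm(\zeta)$ is greater than $d-n'$. We claim that the differences
\begin{equation}\label{diff}
\varphi-[\varphi:g]\,\zeta\qquad\text{and}\qquad c\,\psi-m\,\zeta
\end{equation}
are nonnegative in $\Lambda/I$. This is clear when $\varphi$, respectively $\psi$, lies outside $\Delta$. If $\varphi=j\varepsilon$, then $j\geqslant1$ and $j\equiv[\varphi:g]\pmod\ell$, so that $j\geqslant[\varphi:g]$. If $\psi=j\varepsilon$, then $jc\equiv m\pmod{n'}$ and $jc>d-n'\geqslant m-n'$, so that $jc\geqslant m$. This proves the claim. We now subtract from $\zeta$ the element $nb$, where $b$ is the sum of the absolute values of those differences \eqref{diff} which lie in $I$. This changes neither $c$ nor the image of $\zeta$ in $\Lambda/I$, and it makes all the differences nonnegative in $\Lambda$.

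\medskip

For a finite set $G$, let $\mathcal U(g,G)$ be the set of orders for which, for both signs, a solution of class $g$ exists in $G$. It is open, and it increases with $G$. An equivalence class $\mathcal K$ is compact, so by the above it lies in some $\mathcal U(g,G)$. It is the intersection of the open and closed sets $\mathcal K_G$ of orders having the same signs as $\mathcal K$ on $G$. After enlarging $G$ we thus have $\mathcal K_G\subset\mathcal U(g,G)$. Finitely many such $\mathcal K_G$ cover the space of orders. We take the union of the corresponding sets $G$ and of $F$, and we make it symmetric.

The very general points of a chamber $C$ define orders which all lie in one member of this covering. This gives $g_C$, and the statement at these points. It extends to every $x\in C$ by a passage to the limit, because $G$ is finite and the hypotheses on $x$ in (a) and (b) are open conditions.
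\end{proof}

\subsection{Roofs along a cone}\label{roofs}

Consider an atlas of degree $d$, and a cone $\tau$ of its fan which lies in a wall of degree $d$. Let $V$ be the linear span of $\tau$. By taking tangent cones at a point of the relative interior of $\tau$, we obtain a layering $(W^\tau,k^\tau)$. It is invariant under translation by $V$, and it agrees with the given layering near the relative interior of $\tau$.

By (A2), the lattices of all the regions of $W^\tau$ have the same restriction $\Lambda$ to $V$. Put $\Lambda_0=M_0|_V$. The group $\Lambda/\Lambda_0$ is cyclic, of some order $n$. For each region $R$, the slope modulo $n$ factors through a surjection $\Lambda\to\Z/n$ with kernel $\Lambda_0$. In particular $n$ divides the degree of every wall of $W^\tau$, and so it divides $d$. We suppose that a prime $\ell$ divides $n$, and we use the notation of Section \ref{approx}. Observe that
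\begin{equation}\label{slope}
\text{the slope of }a\in M_R\text{ is divisible by }\ell\quad\Longleftrightarrow\quad a|_V\in\Lambda'.
\end{equation}

Let $R^+$ and $R^-$ be the top and the bottom regions of $W^\tau$, and $\Pi=\pi^{-1}(\pi(V))$. We have $W^\tau\cap\Pi=V$. For $x\in V$ and $y\geqslant0$, we denote by $(x,y)_\pm$ the point of $\Pi$ obtained by adding $\pm y/k^\tau(R^\pm)$ to the last coordinate of $x$. We define $\gamma^\pm:\Lambda\to\Z/n$ as $\mp$ the slope in $M_{R^\pm}$. Then $\psi(x)-my$ is the value at $(x,y)_\pm$ of an element of $M_{R^\pm}$ if and only if $\psi\in\Lambda$ and $m\equiv\gamma^\pm(\psi)\pmod n$.

\begin{prop}\label{roof}
For each $\zeta\in\Lambda\setminus\Lambda'$ there exists a piecewise linear function $\widehat\zeta$ on $N$ such that:
\begin{enumerate}[(1)]
\item On each region $R$ of $W^\tau$, the pieces of $\widehat\zeta$ lie in $M_R$, restrict to $\zeta$ on $V$, and have slopes of absolute value less than $d$.
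\item The value of $\widehat\zeta$ at $(x,y)_\pm$ is $\zeta(x)-c^\pm(\zeta)\,y$.
\end{enumerate}
\end{prop}

\begin{proof}
We first construct a function $A$ satisfying (1), all of whose slopes are negative. On the closure of $R^+$ we take an element of $M_{R^+}$ of slope $-c^+(\zeta)$ which restricts to $\zeta$. We then go down one layer at a time. Let $v_1\leqslant\cdots\leqslant v_q$ define $W^\tau$, suppose that $A$ is defined on $\{s\geqslant v_{i+1}\}$, and let $R$ be a region between $v_i$ and $v_{i+1}$.

The upper boundary of $R$ is a finite union of cones $\omega\supset V$ of codimension one, on each of which $A$ is the restriction of an element of the lattice of the region just above. By (A2) it is also the restriction of some $a_\omega\in M_R$. Since $M_R\cap\omega^\perp$ contains an element of slope between $1$ and $d$, we may suppose that the slope of $a_\omega$ lies in $(-d,0]$. It is not zero, by \eqref{slope}. Let $b_\omega\geqslant0$ be a function on $N_0$ with zero set $\pi(\omega)$, which is the maximum of finitely many elements of $M_0$ vanishing on $V$. By Lemma \ref{PL}, for large $H$ the function
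$$\max_\omega\,(a_\omega-Hb_\omega)$$
agrees with $A$ on the upper boundary of $R$. We use it to extend $A$ to the closure of $R$. The closures of two regions of the same layer meet only on the graph of $v_{i+1}$, so these extensions are compatible.

Symmetrically, we construct a function $A'$ satisfying (1), with positive slopes, and with slope $c^-(\zeta)$ on $R^-$. We have $A\geqslant\zeta(x)$ at $(x,y)_-$ and $A'\geqslant\zeta(x)$ at $(x,y)_+$. Hence $\widehat\zeta=\min(A,A')$ satisfies (2).
\end{proof}

\subsection{Lowering the degree}\label{lower}

\begin{prop}\label{step}
An atlas of degree $d>1$ is dominated by an atlas of degree less than $d$.
\end{prop}

\begin{proof}
We fix a prime factor $\ell$ of $d$. For an atlas of degree at most $d$, let $W_d$ be the union of its walls of degree $d$. We call a point $x$ \textbf{bad} if $x\in W_d$ and $\ell\mid n_x$. This notion depends only on the layering near $x$. A very general point of a wall of degree $d$ is bad, so it suffices to remove the bad points.

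We go through the cones of the original fan in order of increasing dimension. We keep an atlas $(W,k,\Sigma,P)$ of degree at most $d$, dominating the original one, such that:
\begin{quote}
$(*)$ No bad point lies in a cone already treated, and near each bad point the layering agrees with the original one.
\end{quote}
Let $\tau$ be the next cone. If it contains no bad point there is nothing to do. Otherwise its bad points lie in its relative interior, and Section \ref{roofs} applies to $\tau$ in the original atlas, with $\ell\mid n$. We use the notation of that section.

\medskip

\textbf{The set to be covered.} Let $\Omega\subset N$ be the open set of points near which $(W,k)$ and $(W^\tau,k^\tau)$ agree. Its complement is a finite union of cones. Let $D$ be the intersection of $\Omega$ with the relative interior of $\tau$. It is open in $V$, it is contained in $W_d$, and it contains all the bad points of $\tau$. After refining $\Sigma_0$, we may suppose that $D$ is a union of relative interiors of cones of $\Sigma$. Its closure is then a union of cones $\theta\in\Sigma$ of the same dimension as $V$.

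The boundary $\partial D$ of $D$ in $V$ lies in $W_d\cap\tau$ and contains no bad point. If $\kappa$ is one of its cones and $x\in\kappa$ is very general, then $n_x=[\Lambda:\Lambda_0+(\Lambda\cap\kappa^\perp)]$ is prime to $\ell$. Hence some element of $\Lambda\setminus\Lambda'$ vanishes on $\kappa$. We choose a finite set $F\subset\Lambda\setminus\Lambda'$ containing such an element for each $\kappa$. Thus $\mu=\min_F|\varphi|$ vanishes on $\partial D$.

We call a maximal cone $\sigma$ of $\Sigma$ relevant if its interior meets $\Omega$. Then $M_\sigma$ is the lattice of a region of $W^\tau$. For each relevant $\sigma$ we fix finitely many generators of $Q_\sigma$, and we add to $F$ those of their restrictions to $V$ which lie outside $\Lambda'$.

For each $\theta$, let $\theta^+$ and $\theta^-$ be the cones of $\Sigma$ over $\pi(\theta)$ just above and just below $\theta$. Their relative interiors lie in regions with lattices $M_{R^+}$ and $M_{R^-}$. Either $\theta^\pm$ is vertically unbounded, or
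$$\theta^\pm=\{(x,y)_\pm\ :\ x\in\theta,\ 0\leqslant y\leqslant\psi(x)/m\},$$
where $\psi-my$ is the restriction of the equation of a wall of degree $m\leqslant d$. Let $\Psi^\pm$ be the set of these pairs $(\psi,m)$. The form $\psi$ is positive on $\theta\cap D$, because $W\cap\Pi=V$ near the points of $D$. So $\mu$ vanishes wherever $\psi$ does on $\theta$. By Lemma \ref{PL} there is an integer $h$ such that, for all these pairs, $h\psi>\mu$ on $\theta\cap\{\mu>0\}$.

\medskip

\textbf{The function $z$.} We apply Proposition \ref{dioph} to these data. A chamber of $G$ does not meet $\partial D$, so it is contained in $D$ or disjoint from it. For a chamber $C\subset D$, let $G_C$ be the set of elements of class $g_C$ of the form $j\zeta$, where $1\leqslant j<\ell$ and $\zeta\in G$ is positive on $C$. Let $\lambda$ be the sum of the absolute values of a basis of $M_0\cap V^\perp$. Its zero set in $N$ is $\Pi$. We put
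$$\widehat z_C=\min_{\zeta\in G_C}\widehat\zeta,\qquad z_C=\widehat z_C-H\lambda,\qquad O_C=\{z_C>0\}.$$
We claim that for large $H$:
\begin{enumerate}[(i)]
\item The sets $O_C$ are pairwise disjoint and contained in $\Omega$.
\item If $a$ is one of the chosen generators of $Q_\sigma$, for a relevant $\sigma$, and $\varphi=a|_V\notin\Lambda'$, then $[\varphi:g_C]\,z_C\leqslant a$ on $\sigma$.
\end{enumerate}
We apply Lemma \ref{PL}, with $b=\lambda$, to $\min(\widehat z_C,\widehat z_{C'})$ on $N$, to $\widehat z_C$ on $N\setminus\Omega$, and to $[\varphi:g_C]\widehat z_C-a$ on $\sigma$. It then suffices to verify the claim at a point $w=(x,y)_\pm$ of $\Pi$ where $\widehat z_C>0$.

All the elements of $G_C$ are positive at $x$, so that $x\in C$. This gives the disjointness. We choose $\theta$ containing $x$, and $\zeta\in G_C$ as in Proposition \ref{dioph} for this point and this sign. Put $c=c^\pm(\zeta)$ and $y_1=\zeta(x)/c$. We have
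$$0<\widehat z_C(w)\leqslant\zeta(x)-cy,$$
so that $y<y_1$. By (b), the vertical segment $J$ from $x$ to $(x,y_1)_\pm$ is contained in $\theta^\pm$. Its interior therefore meets neither $W$ nor $W^\tau$. The functions $k$ and $k^\tau$ are constant on this interior, and they agree near $x\in\Omega$. Hence $w\in\Omega$, which proves (i).

Suppose now that $w\in\sigma$. If $y>0$, the face $\sigma\cap\theta^\pm$ of $\theta^\pm$ contains an interior point of $J$, hence all of $J$. So in all cases $x\in\sigma$. Thus $\varphi(x)\geqslant0$, and even $\varphi(x)>0$ since $\varphi\in G$. Consider the function
$$y'\longmapsto a\big((x,y')_\pm\big)-[\varphi:g_C]\,(\zeta(x)-cy').$$
It is affine, and it is nonnegative at $0$ by (a). If $y>0$ it is also nonnegative at $y_1$, because $J\subset\sigma$. It is therefore nonnegative at $y$, which proves (ii).

We fix such an $H$, and we let $z$ be the maximum of $0$ and of the $z_C$. Let $R$ be a region of $W$. By (i), Proposition \ref{roof} and \eqref{slope}, the pieces of $z_C$ on $R\cap O_C$ lie in $M_R$. Their slopes are prime to $\ell$, congruent to each other modulo $\ell$, and less than $d$ in absolute value.

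\medskip

\textbf{The new atlas.} We first cut each region $R$ by the hyperplanes $a=0$, for all the pieces $a$ of the $z_C$ on the sets $R\cap O_C$. The boundary of each $O_C$ then lies in the enlarged set $W$. Each new region is thus contained in one $O_C$ or in $\{z=0\}$. Next we cut each region contained in $O_C$ by the non-vertical hyperplanes $a=a'$, where $a$ and $a'$ are pieces of $z_C$ on it. This defines $W'$. We put $k'=\ell k$ on the regions where $z>0$, and $k'=k$ on the others. For a sufficiently fine fan in $N_0$, the adapted fan $\Sigma'$ refines $\Sigma$ and $z$ is linear on its cones.

Let us check the hypotheses of Proposition \ref{transfer}. Let $\sigma'\subset\sigma$ have its interior in $O_C$, let $a$ be a chosen generator of $Q_\sigma$, and $\varphi=a|_V$. If $\varphi\in\Lambda'$ then $a\in Q'_{\sigma'}$ by \eqref{slope}. Otherwise $a-[\varphi:g_C]z_{\sigma'}\in Q'_{\sigma'}$ by \eqref{slope} and (ii). This gives (1). Condition (2) holds because the walls of $W^\tau$ have degree divisible by $n$, and because of the congruence between the slopes. We obtain a dominating atlas.

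Its walls are of four kinds. A wall contained in $W$ on which $z$ vanishes keeps its degree. Any other wall contained in $W$ has its degree divided by $\ell$. A wall coming from a cut $a=0$ has degree at most the absolute value of the slope of $a$, which is less than $d$. Finally, a wall coming from a cut $a=a'$ has degree at most $(2d-2)/\ell<d$, since $k'=\ell k$ on both of its sides. The new atlas thus has degree at most $d$, and
$$W'_d\subset W_d\cap\{z=0\}.$$

It remains to verify $(*)$. Let $x$ be a bad point of the new atlas. As $n'_x$ divides $n_x$, it was already bad. So no element of slope prime to $\ell$, in the lattice of a region of $W$ adjacent to $x$, vanishes at $x$. It follows that $x$ lies neither in the closure of a cut of the first kind, nor in the boundary of any $O_C$. Since $z(x)=0$, the layering has not changed near $x$. Suppose that $x\in\tau$. Then $x\in D$, and for the same reason no element of $G$ vanishes at $x$. Hence $x$ lies in a chamber $C\subset D$, and $z(x)>0$. This is a contradiction, and the proof is complete.
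\end{proof}

Here is the simplest example. Take $M_0=\Z$ and $k=1$, and suppose that the fiber of $W$ over $1$ is $\{0,\frac25\}$. Three steps, with $\ell=5,3,2$, produce the walls $0,\frac13,\frac25,\frac12,1$, with $k=3,15,10,2$ between them. This is the Farey subdivision which gives the usual regular model.

\begin{proof}[Proof of Theorem \ref{tori}]
If $r=0$, we take for $Y=B$ a smooth projective toric scheme on whose cones each element of $E$ has constant sign.

Let $r=1$. Let $W$ be the union of the hyperplanes $s=0$ and $e=0$, for $e\in E\setminus M_0$, and let $k=1$. We choose an adapted fan on whose cones each element of $E$ has constant sign, and we put $P_\sigma=Q_\sigma$. By Proposition \ref{step} this atlas is dominated by one of degree $1$, and by Proposition \ref{transfer} we may suppose that its fan $\Sigma_0$ is smooth and projective. Proposition \ref{one} gives $Y\to B$, with $B$ smooth. By domination, $Y$ resolves $E$.

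Let $r>1$ and $M_1=M_0\oplus\Z^{r-1}$. The previous case gives a toric model $Y_1$ of $M$ which resolves $E$ and is syntomic over a smooth toric model $B_1$ of $M_1$. We embed $B_1$ in a projective space by finitely many characters. By induction, there is a toric model $Y_2$ of $M_1$ which resolves the differences of these characters, together with a syntomic toric morphism $Y_2\to B$. The characters define a birational morphism $Y_2\to B_1$. The scheme $Y=Y_1\times_{B_1}Y_2$ is syntomic over $B$ by (S1), and integral by (S3). It is therefore the closure of $\Spec\Z[M]$ in $Y_1\times Y_2$. Hence it is projective, and it is covered by the charts $\Spec\Z[P_1+P_2]$, where $P_i$ runs over the monoids of $Y_i$. It resolves $E$, and $Y\to B$ is toric.
\end{proof}

\end{document}
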